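# Hamilton cycles from optimal expansion: a Dirac-type theorem for sparse graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $1\le m\le\delta n$. Suppose that in an $n$-vertex graph every set $S$ of fewer than $m$ vertices has at least $\frac32|S|$ external neighbours, and every set of $m$ vertices has at least $(\frac12+\varepsilon)n$. Then the graph is Hamiltonian. Both constants, $\frac32$ and $\frac12$, are best possible. This weakens both hypotheses of the Hefetz–Krivelevich–Szabó criterion, and of its improvement by Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov. The proof is self-contained and also gives explicit constants. For example, every large $(n,d,\lambda)$-graph with $\lambda\le d/100$ is Hamiltonian.

## 1. Introduction

Throughout, $G$ is a graph on a set $V$ of $n$ vertices. For $S\subseteq V$, let $\Gamma(S)$ be the set of vertices with a neighbour in $S$, and let $N(S)=\Gamma(S)\setminus S$. We write $\Gamma_F$ for neighbourhoods in a subgraph $F$. A graph is *$m$-joined* if there is an edge between any two disjoint sets of at least $m$ vertices. An *$(n,d,\lambda)$-graph* is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $\lambda$.

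### Previous results

Hefetz, Krivelevich and Szabó [7] proved the following. Let $n$ be large, let $12\le d\le e^{\sqrt[3]{\log n}}$, and put
$$\mu=\frac{\log n\,\log\log\log n}{\log\log n\,\log d}.$$
If $|N(S)|\ge d|S|$ whenever $|S|\le n/(d\mu)$, and $G$ is $n/(4130\mu)$-joined, then $G$ is Hamiltonian.

The best previous theorem of this type is due to Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [4]. Call $G$ a *$C$-expander* if $n\ge3$, $|N(S)|\ge C|S|$ whenever $|S|<n/(2C)$, and $G$ is $n/(2C)$-joined. They proved that every $C$-expander is Hamiltonian when $C$ is a sufficiently large constant. This settled the Krivelevich–Sudakov conjecture that $(n,d,\lambda)$-graphs are Hamiltonian once $d/\lambda$ exceeds a large constant.

Later extensions use information about degrees and edge counts. Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [2] proved a Dirac-type theorem for graphs without dense spots. In particular, a spanning subgraph of an $(n,d,\lambda)$-graph with minimum degree at least $(\frac12+\gamma)d$ is Hamiltonian if $d/\lambda\ge C(\gamma)$. Their $C(\gamma)$ is of tower type, and they ask for the optimal dependence. Bradač and Janzer [1] and Müyesser [9] treat regular graphs with much weaker expansion and at least polylogarithmic degree. Dirac-type conditions on neighbourhoods of sets of bounded size were studied by Faudree, Gould, Jacobson and Lesniak [5].

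### New results

For a positive integer $m$, consider the condition

> **(E)** $\quad|N(S)|\ge\frac32|S|$ for every $S\subseteq V$ with $|S|<m$.

**Theorem 1.** *For every $\varepsilon>0$ there is $\delta>0$ such that the following holds. Let $1\le m\le\delta n$. If $G$ satisfies* (E) *and*

> **(D)** $\quad|N(S)|\ge(\frac12+\varepsilon)n$ *for every $S\subseteq V$ with $|S|=m$,*

*then $G$ is Hamiltonian.*

In an $m$-joined graph every $m$-set has more than $n-2m$ external neighbours. Hence Theorem 1 implies the Hamiltonicity theorems of [7] and [4]. It lowers the expansion factor, which is $12$ in [7] and a large constant in [4], to $\frac32$. It also replaces joinedness by the weaker condition (D). The case $m=1$ is the asymptotic form of Dirac's theorem.

For joined graphs we obtain an explicit range of $m$.

**Theorem 2.** *Let $n$ be sufficiently large and $m\le n/99$. Every $m$-joined graph on $n$ vertices satisfying* (E) *is Hamiltonian. In particular, every sufficiently large $50$-expander is Hamiltonian.*

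The method also gives an explicit constant in the Krivelevich–Sudakov conjecture, and makes the tower-type bound of [2] polynomial, in both cases for large $n$.

**Theorem 3.** *There is an absolute constant $\kappa>0$ such that the following hold for every $(n,d,\lambda)$-graph $H$ with $d\ge1$.*

*(a) If $n$ is sufficiently large and $\lambda\le d/100$, then $H$ is Hamiltonian.*

*(b) If $0<\gamma\le\frac12$, $n\ge n_0(\gamma)$ and $\lambda\le\kappa\gamma^{5/2}d$, then every spanning subgraph of $H$ with minimum degree at least $(\frac12+\gamma)d$ is Hamiltonian.*

### Sharpness

The graph $K_{a,a+1}$ shows that $\frac12$ in (D) cannot be lowered.

For (E), let $s\ge3$ be odd and $s<m\le n/99$. Take a clique on $n-s$ vertices and an independent set $I$ of $s$ further vertices. Join all of $I$ to a common set of $(s-1)/2$ clique vertices. Also give each vertex of $I$ one private neighbour in the clique.

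A Hamilton cycle would need $2s$ edges at $I$, but it can use at most $(s-1)+s$. On the other hand, the graph is $m$-joined, and the inequality in (E) holds for every set except $I$, for which $|N(I)|=\frac32|I|-\frac12$. Thus $\frac32$ cannot be lowered in Theorem 1 or Theorem 2.

### Method

We follow the overall plan of [4]: perform Pósa rotations [10] in two separate parts of a spanning linear forest, and finish with a linking structure. Our linking structure is a chain of comparators, as in the sorting-network method of [8] and the Hamilton routers of Bowtell, Montgomery, Müyesser and Pokrovskiy (see [9]). We embed it by the Friedman–Pippenger method [6] with rollback [3]. We prove the versions of these tools that we need.

There are four new ingredients.

- Expansion $\frac32$ suffices to cover all poorly expanding vertices (Lemma 5).
- Two families of rotations can be made independent, so that Dirac's counting argument applies (Lemma 7).
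- Maximising the product of the path orders keeps half the vertices on short paths (Lemma 8).
- Under (D), boundedly many sets control the neighbourhoods of all large sets (Section 6).

## 2. The main proposition

Call $A\subseteq V$ *rich* if $|\Gamma(S)\cap A|\ge17m$ for every $m$-set $S\subseteq V$. All three theorems follow from the next statement.

**Proposition 4.** *Fix $c>0$ and let $n$ be sufficiently large. Let $m\ge cn$ be an integer and let $q\ge34m$. Suppose that $G$ satisfies* (E) *and the following two conditions.*

> **(D′)** *Every $m$-set $S$ has $|\Gamma(S)|\ge n/2+q+9m$.*
>
> **(R)** *Every family of disjoint vertex sets, each of size at most $\sqrt n$ and together covering at least $n/2$ vertices, has two disjoint subfamilies whose unions are rich and have total size at most $q$.*

*Then $G$ is Hamiltonian.*

Sections 3–5 prove Proposition 4, and we assume its hypotheses there. Note that (D′) forces $n/2\ge43m$. Since $m\ge cn$, any quantity that is $o(n)$ is also $o(m)$.

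A *linear forest* is a graph whose components are paths. Single vertices count as paths.

## 3. Covering the poorly expanding vertices

**Lemma 5.** *Let $X\subseteq V$ satisfy $|N(S)|\ge\frac32|S|$ for all $S\subseteq X$. Then $G[X\cup N(X)]$ contains a linear forest in which every vertex of $X$ has degree $2$.*

*Proof.* We first find an ordering of $X$ and weights $w(x,y)\in\{0,1,2\}$, for $x\in X$ and $y$ adjacent to $x$, such that:

- $\sum_y w(x,y)=3$ for every $x\in X$;
- $\sum_x w(x,y)\le2$ for every $y$;
- if $w(x,y)>0$, then either $y\notin X$ or $y$ comes after $x$.

Call $y$ a *target* of $x$ if $w(x,y)>0$.

We use induction on $|X|$, the empty case being trivial. For $X'\subseteq X$ put $f(X')=3|X'|-2|N(X')\setminus X|$. Since $f(X)\le0=f(\emptyset)$, some proper subset $X'$ maximises $f$. For $S\subseteq X\setminus X'$, the inequality $f(X'\cup S)\le f(X')$ gives
$$2\,|N(S)\setminus(X\cup N(X'))|\ge3|S|.$$
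Apply Hall's theorem with three copies of each vertex of $X\setminus X'$ and two copies of each vertex outside $X\cup N(X')$. This gives weights for $X\setminus X'$ whose targets lie outside $X\cup N(X')$. Induction gives an ordering and weights for $X'$, with targets in $X'\cup N(X')$. Placing $X'$ before $X\setminus X'$ completes the induction.

Now process $X$ in order, starting with no edges. At the turn of $x$, we add edges from $x$ to its targets until $x$ has degree $2$, keeping the graph a linear forest. Just before this turn, $x$ has degree at most $2$, and each target $y$ of $x$ has degree at most $2-w(x,y)\le1$.

If $x$ has degree $1$, at most one of its targets lies on its path. It has at least two targets, so we can use another.

If $x$ has degree $0$, it either has three targets, or has two targets of which one has weight $2$ and is therefore isolated. In both cases two of its targets lie on different paths, and we join $x$ to those two.

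No edge is added at $x$ after its turn. ∎

Write $S^+=S\cup N(S)$. From now on, fix a set $X$ that is inclusion-maximal subject to $|X|<m$ and $|X^+|\le8|X|$.

Let $S\subseteq V\setminus X$ be nonempty with $|S|\le2m$. Then $|(X\cup S)^+|>8|X\cup S|$. This follows from maximality if $|X\cup S|<m$, and from (D′) otherwise. Hence $|S^+\setminus X^+|>8|S|$, and so
$$|\Gamma(S)\setminus X^+|\ge7|S|\qquad\text{for all }S\subseteq V\setminus X\text{ with }|S|\le2m.\tag{1}$$

By (E) and Lemma 5, we may fix a linear forest $F_0\subseteq G[X^+]$ in which every vertex of $X$ has degree $2$. Note that $|X^+|\le8m$.

## 4. Rotating linear forests

In this section we are given a set $V'\supseteq X^+$ and a set $T\subseteq V'\setminus X^+$ of even size. Put $Y=V'\setminus(X^+\cup T)$. We assume that
$$|T|=o(n),\qquad|V\setminus V'|\le q+o(n),\tag{2}$$
$$|\Gamma(S)\cap Y|\ge\min\{4|S|,3m\}\qquad\text{for all }S\subseteq V\setminus X.\tag{3}$$
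From (D′) and (2),
$$|\Gamma(S)\cap Y|\ge n/2+m-o(n)\qquad\text{whenever }|S|\ge m.\tag{4}$$

A spanning linear forest $F$ of $G[V']$ is *admissible* if it contains $F_0$ and every vertex of $T$ has degree at most $1$. The *deficiency* of $v\in V'$ is $1-\deg_F(v)$ if $v\in T$, and $2-\deg_F(v)$ otherwise. The total deficiency is even. Vertices of $X$ always have deficiency zero.

Let $x$ have positive deficiency, and call it the *active* vertex. Let $y\in Y$ with $xy\in E(G)\setminus E(F)$. If $y$ is an end of a path not containing $x$, then $F+xy$ is admissible. We call this an *augmentation*.

Otherwise there is an edge $yx'$ of $F$ for which $F+xy-yx'$ is admissible:

- if $y$ is on the path of $x$, take the edge at $y$ leading towards $x$;
- if $y$ is on another path, either edge at $y$ works.

This is a *rotation* with *pivot* $y$. It moves one unit of deficiency from $x$ to $x'$, which becomes the active vertex.

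A *rule* chooses one rotation for each current forest, active vertex and available pivot. Fix an admissible $F$, a set $S_0$ of vertices of positive deficiency, a set $Y'\subseteq Y$ and a rule. Consider rotation sequences that start from $F$ with active vertex in $S_0$, use pivots in $Y'$ and follow the rule. Let $S_j$ be the set of active vertices reached by such sequences of length at most $j$.

**Lemma 6.** *Suppose that no augmentation is available after any such sequence of length at most $j$. Then*
$$\Gamma(S_j)\cap Y'\subseteq S_j\cup\Gamma_F(S_{j+1}).$$
*Consequently, if $|\Gamma(S_j)\cap Y'|\ge\min\{4|S_j|,3m\}$, then $|S_{j+1}|\ge\min\{\frac32|S_j|,m\}$.*

*Proof.* Let $y\in Y'$ be adjacent to $x\in S_j$, and suppose $y\notin S_j\cup\Gamma_F(S_j)$. Consider a sequence of length at most $j$ reaching $x$.

The vertex $y$ is never active in this sequence. It is also never a pivot, because its first use as a pivot would put one of its $F$-neighbours in $S_j$. So the edges at $y$ are still those of $F$. We can therefore rotate at $y$, which puts an $F$-neighbour of $y$ in $S_{j+1}$.

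The last assertion follows from $|\Gamma(S_j)\cap Y'|\le|S_j|+2|S_{j+1}|$ and $S_j\subseteq S_{j+1}$. ∎

Put $\ell=\lceil3\log n\rceil$, so that $(3/2)^\ell\ge n$.

**Lemma 7 (merging).** *Let $F$ be admissible with positive total deficiency. Let $U_1,U_2$ be disjoint sets, each a union of components of $F$ of order at most $\sqrt n$. Suppose that $|(U_1\cup U_2)\cap Y|\le q$, and that $|\Gamma(S)\cap U_i\cap Y|\ge16m$ for $i=1,2$ and every $m$-set $S$. Then some admissible forest has one more edge than $F$ and differs from $F$ in at most $\log^3n$ edges.*

*Proof.* Every forest below differs from $F$ in $O(\ell^2)$ edges. We may therefore assume that no augmentation is ever available.

**Step 1: expanding cores.** For $B_1,B_2\subseteq V'$ write
$$B=B_1\cup B_2,\qquad Y_i=(U_i\cap Y)\setminus(B\cup\Gamma_F(B)).$$
Choose $B_1,B_2$ with $|B_1|+|B_2|$ maximum subject to $|B_i|<m$ and $|\Gamma(B_i)\cap Y_i|\le7|B_i|$ for $i=1,2$. We claim that
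$$|\Gamma(S)\cap Y_i|\ge\min\{7|S|+1,\,3m+13\}\qquad\text{for all nonempty }S\subseteq V'\setminus B.\tag{5}$$

If $|B_i\cup S|<m$, the first bound holds, since otherwise we could add $S$ to $B_i$. (Doing so only shrinks $Y_1$ and $Y_2$.) If $|B_i\cup S|\ge m$, then
$$|\Gamma(S)\cap Y_i|\ge16m-3|B|-7|B_i|\ge3m+13.$$
This proves (5).

Put $Z_i=U_i\setminus B$. Call $y\in Y_i$ *spoilt* if it has a neighbour outside $Z_i$ in the current forest. No vertex is spoilt in $F$.

**Step 2: moving a unit of deficiency into each $Z_i$.** Select two units of deficiency. We first move them out of $B$, one after the other.

Start from the vertex holding the unit, and use all pivots in $Y$ with any rule. Lemma 6 and (3) give $|S_\ell|\ge m$. Then Lemma 6 and (4) give $|S_{\ell+1}|\ge n/6>|B|$. So at most $\ell+1$ rotations move the unit out of $B$. We stop as soon as it is outside $B$.

In each of these rotations the old active vertex is in $B$, so only the pivot can become spoilt. An unspoilt pivot in $Y_i$ produces an active vertex in $Z_i$, which ends the sequence. Thus the two sequences spoil at most two vertices in total.

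Next, for $i=1,2$ in turn, rotate the $i$th unit once, at an unspoilt pivot in $Y_i$. Such a pivot is available because, by (5), the active vertex has at least eight neighbours in $Y_i$. The unit moves into $Z_i$. This rotation can spoil only the pivot and the old active vertex, and the latter only if it lies in $Y_{3-i}$.

Each $Y_i$ now has at most four spoilt vertices. Let $Y_i'$ be the set of its unspoilt vertices. By (5),
$$|\Gamma(S)\cap Y_i'|\ge\min\{4|S|,3m\}\qquad\text{for all }S\subseteq Z_i.\tag{6}$$
We have used at most $2\ell+4$ rotations, so at most $2\ell+4$ forest edges leave $U_i$.

**Step 3: making the two sides independent.** Fix $i$. An *$i$-rotation* is a rotation with active vertex in $Z_i$ and pivot in $Y_i'$. It changes only edges inside $Z_i$. Hence the active vertex stays in $Z_i$, and no vertex of $Y_1'\cup Y_2'$ becomes spoilt. By Lemma 6 and (6), every rule reaches at least $m$ active vertices within $\ell$ such rotations.

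An *exit* is a forest edge with exactly one end in $U_i$. A *piece* is a component of the current forest restricted to $U_i$, and its *type* is its number of exits. Pieces of type $0$ are whole paths of the forest. The *active piece*, which contains the active vertex, has type $0$ or $1$.

An $i$-rotation with pivot in the active piece preserves the type of that piece and changes no other piece. An $i$-rotation with pivot in another piece $K$ cuts $K$ in two. The part containing the pivot is attached to the old active piece, and the other part becomes active.

We alternate between the following two phases, using only $i$-rotations.

*Phase A: the active piece has type $1$.* Use this rule: at a pivot in another piece of type $1$, delete the edge leading towards the exit of that piece. This is a valid rotation whether or not the two pieces lie on the same path. At other pivots use any valid rotation.

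Until a pivot in a type-$0$ piece is used, the active piece has type $1$, the number of type-$2$ pieces is constant, and the type-$0$ pieces are untouched.

Some sequence of at most $\ell+1$ rotations uses a pivot in a type-$0$ piece. Indeed, $S_\ell$ has at least $3m$ neighbours in $Y_i'$ by (6). But at the start of the phase, all but $O(\ell^2\sqrt n)$ vertices of $U_i$ lie on unaltered paths of $F$, which are type-$0$ pieces.

Perform such a sequence up to and including its first pivot in a type-$0$ piece. The active piece now has type $0$, and the number of type-$2$ pieces is unchanged.

*Phase B: the active piece has type $0$.* Use this rule: at a pivot in a piece of type $1$, delete the edge leading away from the exit. As long as the active piece has type $0$, this is valid, because the pivot is then an interior vertex of another path. In all other situations use any valid rotation.

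Until a pivot in a type-$2$ piece is used, the active piece has type $0$, and the type-$2$ pieces remain exactly the same subgraphs.

Suppose some sequence of at most $\ell$ rotations uses a pivot in a type-$2$ piece. Perform it up to and including the first such pivot. This reduces the number of type-$2$ pieces by one, and we return to Phase A. If there is no such sequence, we stop.

Initially there are at most $\ell+2$ type-$2$ pieces, so we stop after $O(\ell^2)$ rotations. We then have a forest $F^{(i)}$ and an $m$-set $A_i\subseteq Z_i$ with the following property.

> For each $v\in A_i$, at most $\ell$ further $i$-rotations give a forest $F^{(i)}_v$ in which $v$ is active and lies in a type-$0$ piece, and whose type-$2$ pieces are those of $F^{(i)}$.

Run this procedure for $i=1$. Then run it for $i=2$, starting from $F^{(1)}$ and using the second unit of deficiency.

For $v_1\in A_1$ and $v_2\in A_2$, obtain $F_{v_1v_2}$ from $F^{(2)}_{v_2}$ by replacing its edges inside $U_1$ with those of $F^{(1)}_{v_1}$. The forests $F^{(2)}_{v_2}$ and $F^{(1)}$ agree on all edges meeting $U_1$. So $F_{v_1v_2}$ has the degrees of $F^{(1)}_{v_1}$ on $U_1$ and those of $F^{(2)}_{v_2}$ elsewhere. It also contains $F_0$.

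Moreover, $F_{v_1v_2}$ is acyclic. A cycle inside $U_1$ would lie in $F^{(1)}_{v_1}$. Any other cycle meets $U_1$ only in type-$2$ pieces, which are unchanged, so it would lie in $F^{(2)}_{v_2}$.

Thus $F_{v_1v_2}$ is admissible. For both $i$, the vertex $v_i$ has positive deficiency in it and lies on a path contained in $U_i$.

**Step 4: Dirac's count.** The set $V_0=V'\setminus(U_1\cup U_2)$ is a union of paths of $F$. Let $Y_0$ consist of the vertices of $Y\cap V_0$ whose incident edges are the same in $F^{(2)}$ as in $F$. Put $a=|V\setminus Y_0|$. By (2),
$$a\le2q+8m+o(n),\qquad|V_0|\le n-a+8m+o(n).$$
Let $I_i=\Gamma(A_i)\cap Y_0$. By (D′),
$$|I_1|+|I_2|\ge n+2q+18m-2a\ge n-a+10m-o(n)>|V_0|.$$

Every vertex of $I_1$ has degree $2$ in $F$, since otherwise some $F_{v_1v_2}$ has an augmentation. Orient the paths of $F$. The successors of the vertices of $I_1$ are distinct vertices of $V_0$, so some $u_1\in I_1$ has its successor $u_2$ in $I_2$. Choose $v_i\in A_i$ adjacent to $u_i$. Then
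$$F_{v_1v_2}-u_1u_2+u_1v_1+u_2v_2$$
is admissible, because $v_1$, $v_2$ and the edge $u_1u_2$ lie on three different paths of $F_{v_1v_2}$. It has one more edge than $F$. ∎

**Lemma 8.** *If $T=\emptyset$, then some admissible forest has at most $n/\log^7n$ paths.*

*Proof.* Admissible forests exist: add isolated vertices to $F_0$. Choose one, $F$, with the minimum number $k$ of paths. Subject to this, maximise the product of the orders of its paths. No sequence of rotations from $F$ leads to an augmentation. Suppose that $k>n/\log^7n$.

Let $S_0$ contain one end of each path of order at most $2n/k$. Then $|S_0|\ge k/2$. Use all pivots in $Y$, with the following rule. If the pivot $y$ lies on a path $P$ other than the active one, make a shorter component of $P-y$ the new active path.

Put $j=\lceil\log_{3/2}(2n/k)\rceil=O(\log\log n)$. By Lemma 6 and (3), $|S_j|\ge m$.

Each rotation either preserves all path orders, or replaces one inactive path by an inactive path of at least half its order. So $t$ rotations reduce the product of the orders of the inactive paths by a factor of at most $2^t$. By the choice of $F$, the order of the active path grows by a factor of at most $2^t$. During the first $j+1$ rotations it is therefore at most
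$$b:=2^{j+1}\cdot2n/k=(\log n)^{O(1)}.$$

Define the *depth* of a vertex as its distance in $F$ from the nearest end of its path. In a rotation sequence, *mark* every active vertex and pivot used so far. We claim that after $t\le j+1$ rotations, all marked vertices have depth at most $tb$.

This holds for $t=0$. Just before each of the first $j+1$ rotations, its pivot and its new active vertex are within distance $b$ of an end in the current forest. Walk from either of them towards that end, stopping early if a marked vertex is reached. Unmarked vertices have the same incident edges as in $F$. So the walk uses only edges of $F$, and it finishes at a marked vertex or at an end of a path of $F$. The claim follows by induction.

By Lemma 6, every vertex of $\Gamma(S_j)\cap Y$ has depth at most $(j+1)b+1$. By (4), there are at least $n/2+m-o(n)$ such vertices. Only $o(n)$ of them lie on paths of order greater than $\sqrt n$, since there are at most $\sqrt n$ such paths.

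Hence the sets $V(P)\cap Y$, over the paths $P$ of $F$ of order at most $\sqrt n$, cover at least $n/2$ vertices. Applying (R) to them gives sets $U_1,U_2$ as in Lemma 7. That lemma contradicts the minimality of $k$. ∎

## 5. Closing the cycle

### An embedding lemma

Consider pairs $(W,h)$, where $W\subseteq V\setminus X^+$ is a set of unused vertices and $h:V\setminus X\to\{0,\dots,7\}$. Call the pair *good* if
$$\sigma(S):=|\Gamma(S)\cap W|-\sum_{v\in S}h(v)\ge0\qquad\text{for all }S\subseteq V\setminus X\text{ with }|S|\le2m.$$
By (1), the pair with $W=V\setminus X^+$ and $h\equiv7$ is good. Write $\mathbf 1_v$ for the indicator function of $v$.

**Lemma 9.** *Let $(W,h)$ be good, with $|V\setminus W|\le n/2+q-6m$.*

*(a) For all but at most $7m$ vertices $w\in W$, the pair $(W-w,h)$ is good.*

*(b) If $h(v)\ge1$, then $v$ has a neighbour $w\in W$ such that $(W-w,h-\mathbf 1_v)$ is good.*

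*(c) If $h(v)\le6$ and $w\notin W\cup X^+$ is adjacent to $v$, then $(W+w,h+\mathbf 1_v)$ is good.*

*Proof.* Call $S\subseteq V\setminus X$ *tight* if $|S|\le2m$ and $\sigma(S)=0$. If $m\le|S|\le2m$, then (D′) gives $\sigma(S)\ge15m-14m>0$. So tight sets have size less than $m$. Since $\sigma$ is submodular, the union of two tight sets is tight. Hence every union of tight sets is tight.

For (a), let $S^*$ be the union of all tight sets. Any $w\in W\setminus\Gamma(S^*)$ works, and $|\Gamma(S^*)\cap W|\le7m$.

Suppose (b) fails. Then each neighbour $w\in W$ of $v$ lies in $\Gamma(S_w)$ for some tight set $S_w$ not containing $v$. The union $S$ of these sets, possibly empty, is tight. But then $\sigma(S\cup\{v\})=-h(v)<0$, a contradiction.

Part (c) is immediate from the definition. ∎

In (b), we call $w$ a *child* of $v$. Part (c) lets us return a child to $W$. A vertex taken by (a) can also be returned, since enlarging $W$ preserves goodness. Throughout the construction, $h(v)$ equals $7$ minus the current number of children of $v$. No vertex will have more than three children, so $h\ge4$ at all times.

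### Reserved paths

Using (a) for first vertices and (b) for the others, build disjoint paths of order $L=\lceil\log^3n\rceil$ until they cover at least $n/2$ vertices. Lemma 9 applies throughout, because $|V\setminus W|\le n/2+8m+L$.

By (R), there are disjoint subfamilies $\mathcal Q_1,\mathcal Q_2$ of these paths whose vertex sets are rich and have total size at most $q$. Keep
$$\mathcal Q=\mathcal Q_1\cup\mathcal Q_2=\{Q_1,\dots,Q_t\},\qquad t\le n/L,$$
and return the vertices of all other paths to $W$.

### Connections

Put $r=\lceil\log_2m\rceil+2$. Suppose that $|V\setminus W|\le q+8m+o(n)$. We can then connect two used vertices $a,b\notin X^+$ by a path of length $2r$ through $W$, as follows.

Give each of $a$ and $b$ a new child. From each of these two children grow a complete binary tree of depth $r-2$. Each tree has fewer than $4m$ vertices and at least $m$ leaves. During this process $|V\setminus W|\le q+17m$, so Lemma 9 applies.

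By (D′), at least $2q+18m>(q+17m)+7m$ vertices have a neighbour among the leaves of each tree. So we can take one such vertex from $W$ using (a). It completes an $a$–$b$ path of length $2r$. Return all tree vertices not on this path to $W$.

If $a=b$, the same procedure gives a cycle of length $2r$ through $a$.

### Switches

For each $s\in\{1,\dots,t\}$, take a new vertex by (a) and build a cycle $C_s$ of length $2r$ through it. Label its vertices $v^s_j$, $j\in\mathbb Z_{2r}$, in cyclic order. Then build the following *connecting paths*:

- from $v^s_j$ to $v^s_{-j}$ for $2\le j\le r-1$ (the *rungs* of $C_s$);
- from $v^s_1$ to one end of $Q_s$, and from $v^s_{-1}$ to the other end;
- from $v^s_r$ to $v^{s+1}_0$, with $s+1$ taken modulo $t$.

Every vertex of every $C_s$ is an end of exactly one connecting path. No vertex has more than three children. The cycles and connecting paths use $O(tr^2)=o(n)$ vertices, so the connection procedure is always available.

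The cycle $C_s$ has two perfect matchings. Each contains exactly one of the edges $v^s_jv^s_{j+1}$ and $v^s_{-j}v^s_{-j-1}$ for every $0\le j<r$, alternating with $j$. So each matching forms, together with the rungs, two paths covering $C_s$ and its rungs. We call these two paths *strands*.

For one matching, the strands join $v^s_0$ to $v^s_1$ and $v^s_{-1}$ to $v^s_r$. For the other, they join $v^s_0$ to $v^s_{-1}$ and $v^s_1$ to $v^s_r$.

### Proof of Proposition 4

Let $W$ be the final set of unused vertices. Since $h\ge4$, we have $|\Gamma(S)\cap W|\ge4|S|$ for all $S\subseteq V\setminus X$ with $|S|\le2m$.

First take $V'=W\cup X^+$ and $T=\emptyset$. Conditions (2) and (3) hold. Lemma 8 gives an admissible forest with at most $n/\log^7n$ paths.

Now add the paths of $\mathcal Q$ to this forest and their vertices to $V'$. Let $T$ be the set of ends of the paths of $\mathcal Q$. Conditions (2) and (3) still hold. The forest is admissible, with total deficiency at most $2n/\log^7n$.

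While the total deficiency is positive, apply Lemma 7, taking $U_i$ to be the union of those paths of $\mathcal Q_i$ at whose vertices no edge has yet changed. Each application lowers the deficiency by $2$, so at most $n/\log^4n$ edges change in total. The affected paths of $\mathcal Q$ therefore contain at most $2Ln/\log^4n=o(n)$ vertices. Thus every $m$-set always has at least $17m-o(n)\ge16m$ neighbours in $U_i\cap Y$, and Lemma 7 remains applicable.

We finish with a spanning linear forest of $G[V']$ in which the vertices of $T$ have degree $1$ and all others have degree $2$. Add all connecting paths and one perfect matching of each $C_s$. The result is a $2$-factor of $G$, and each of its cycles meets some $C_s$.

Choose the matchings to minimise the number of cycles. If the two strands of some $C_s$ lay on different cycles, changing the matching of $C_s$ would merge those two cycles. So for each $s$ both strands lie on one cycle. The paths from $v^s_r$ to $v^{s+1}_0$ show that this is the same cycle for every $s$. Hence the $2$-factor is a Hamilton cycle. ∎

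## 6. Proofs of the theorems

### Proof of Theorem 1

We may assume $\varepsilon\le\frac12$. Put $\eta=\varepsilon^2/250$ and $\delta=\eta^{1+1/\eta}$. It suffices to prove the theorem for large $n$, since we can afterwards decrease $\delta$ so that $\delta n\ge1$ forces $n$ to be large.

Suppose (E) and (D) hold with parameter $m_0\le\delta n$. We apply Proposition 4 with
$$m=\lceil2\eta n\rceil,\qquad q=\varepsilon n/2.$$
We have $q\ge34m$ and $q+9m\le\varepsilon n$, so (D′) holds. Condition (E) holds with parameter $m$, because a set with $m_0\le|S|<m$ has $|N(S)|\ge n/2-m\ge\frac32m$. It remains to verify (R).

Call a set $A$ *stable* if $|\Gamma(A)\setminus\Gamma(A')|\le\eta n$ for every $A'\subseteq A$ with $|A'|\ge\eta|A|$. Replacing an unstable set by a subset witnessing its instability shrinks its neighbourhood by more than $\eta n$. This can be repeated fewer than $1/\eta$ times. So every set of at least $\eta n$ vertices contains a stable set of size at least $\delta n$.

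We can therefore partition $V$ into a set of fewer than $\eta n$ vertices and stable sets $A_1,\dots,A_k$, each of size at least $\delta n$. Then $k\le1/\delta$, and $|\Gamma(A_j)|\ge(\frac12+\varepsilon)n$ by (D).

Every $m$-set $S$ has more than $\eta n$ vertices in $A_1\cup\dots\cup A_k$. Hence $|S\cap A_j|\ge\eta|A_j|$ for some $j$, and for this $j$,
$$|\Gamma(A_j)\setminus\Gamma(S)|\le\eta n.\tag{7}$$

Now take a family as in (R). Its union meets every $\Gamma(A_j)$ in at least $\varepsilon n$ vertices. Assign its members independently: to the first subfamily with probability $\varepsilon/5$, to the second with probability $\varepsilon/5$, and otherwise to neither. Let $U_1,U_2$ be the two unions.

Each of the variables $|U_i|$ and $|U_i\cap\Gamma(A_j)|$ has variance at most $n^{3/2}$, and there are boundedly many of them. By Chebyshev's inequality, some outcome satisfies $|U_1|+|U_2|\le q$ and $|U_i\cap\Gamma(A_j)|\ge\varepsilon^2n/6$ for all $i,j$. By (7), every $m$-set has at least $\varepsilon^2n/6-\eta n\ge17m$ neighbours in each $U_i$. This proves (R). ∎

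### Proof of Theorem 2

In an $m$-joined graph, every set $S$ with $|S|\ge m$ has $|N(S)|>n-|S|-m$. So we may increase $m$ to $\lfloor n/99\rfloor$ while preserving both hypotheses. Put $q=38.5m$.

Every $m$-set has $|\Gamma(S)|\ge n-2m\ge n/2+q+9m$, which is (D′). It also follows that every set of at least $19m$ vertices is rich. Given a family as in (R), greedily choose two disjoint subfamilies, each covering between $19m$ and $19m+\sqrt n$ vertices. This proves (R), and Proposition 4 applies. ∎

### Proof of Theorem 3

We use the standard estimate
$$\sum_v\bigl(d_H(v,A)-d|A|/n\bigr)^2\le\lambda^2|A|,\tag{8}$$
where $d_H(v,A)$ is the number of neighbours of $v$ in $A$. We also use its consequence, the expander mixing lemma: $\bigl|e_H(A,B)-d|A||B|/n\bigr|\le\lambda\sqrt{|A||B|}$.

Let $G$ be a spanning subgraph of $H$ with minimum degree at least $\alpha d$, where $\alpha\ge\frac12$. For nonempty $S$, the mixing lemma gives
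$$\alpha\le\frac{|\Gamma_G(S)|}{n}+\frac\lambda d\sqrt{\frac{|\Gamma_G(S)|}{|S|}}.\tag{9}$$
If $\lambda\le d/100$ and $|S|\le n/99$, this forces $|\Gamma_G(S)|\ge\frac52|S|$. So $G$ satisfies (E) for every $m\le n/99$.

**(a)** By the mixing lemma, $H$ is $m$-joined for $m=\lfloor n/99\rfloor>n/100$. Apply Theorem 2.

**(b)** Let $G$ be the given subgraph, and let $\kappa$ be a sufficiently small absolute constant. Put $m=\lfloor\gamma^2n/10^4\rfloor$ and $q=\gamma n/4\ge34m$. Condition (E) holds as above. By (9), every $m$-set has $|\Gamma_G(S)|\ge(1+\gamma)n/2$, which gives (D′).

Let $\mathcal B$ be a family as in (R), with union $A$. Call a vertex *typical* if it has at least $\gamma d/2$ neighbours in $A$ in the graph $G$. By (8) applied to $V\setminus A$, all but $4\kappa^2\gamma^3n$ vertices are typical. Also by (8),
$$\sum_v\sum_{B\in\mathcal B}d_G(v,B)^2\le\lambda^2n+d^2\sqrt n.$$

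Form $U_1,U_2$ at random as in the proof of Theorem 1, now with probabilities $\gamma/10$. By Chebyshev's inequality, the expected number of typical vertices $v$ with $d_G(v,U_i)<\gamma^2d/40$ is at most
$$\frac{(\gamma/10)(\lambda^2n+d^2\sqrt n)}{(\gamma^2d/40)^2}\le160\kappa^2\gamma^2n+o(n).$$
Moreover, $|U_1|+|U_2|\le q$ with probability $1-o(1)$. So by Markov's inequality, some outcome has $|U_1|+|U_2|\le q$ and has $d_G(v,U_i)\ge\gamma^2d/40$ for both $i$ and all but $m/2$ vertices $v$.

If some $m$-set had fewer than $17m$ neighbours in $U_i$ in the graph $G$, the mixing lemma would give
$$\gamma^2dm/80\le17dm^2/n+5\lambda m,$$
which is false for small $\kappa$. So $U_1$ and $U_2$ are rich. Thus (R) holds, and Proposition 4 applies. ∎

## References

1. D. Bradač and O. Janzer, *Hamiltonicity of regular sublinear expanders*, arXiv:2605.15043.
2. N. Draganić, J. Kim, H. Lee, D. Munhá Correia, M. Pavez-Signé and B. Sudakov, *Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions*, arXiv:2507.22807.
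3. N. Draganić, M. Krivelevich and R. Nenadov, *Rolling backwards can move you forward: on embedding problems in sparse expanders*, Trans. Amer. Math. Soc. 375 (2022).
4. N. Draganić, R. Montgomery, D. Munhá Correia, A. Pokrovskiy and B. Sudakov, *Hamiltonicity of expanders: optimal bounds and applications*, arXiv:2402.06603.
5. R. J. Faudree, R. J. Gould, M. S. Jacobson and L. M. Lesniak, *Neighborhood unions and a generalization of Dirac's theorem*, Discrete Math. 105 (1992), 61–71.
6. J. Friedman and N. Pippenger, *Expanding graphs contain all small trees*, Combinatorica 7 (1987), 71–76.
7. D. Hefetz, M. Krivelevich and T. Szabó, *Hamilton cycles in highly connected and expanding graphs*, Combinatorica 29 (2009), 547–568; arXiv:math/0612751.
8. J. Hyde, N. Morrison, A. Müyesser and M. Pavez-Signé, *Spanning trees in pseudorandom graphs via sorting networks*, Proc. Amer. Math. Soc. 153 (2025).
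9. A. Müyesser, *Hamiltonicity of mildly pseudorandom regular graphs*, arXiv:2609.35766.
10. L. Pósa, *Hamiltonian circuits in random graphs*, Discrete Math. 14 (1976), 359–364.
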